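\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\allowdisplaybreaks[2]

\newcommand{\IB}{{\mathbb B}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\IN}{{\mathbb N}}
\newcommand{\IT}{{\mathbb T}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HI}{\textup{(HI)}}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\ip}[1]{\mathopen{\langle}#1\mathclose{\rangle}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
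\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title[Fullness for actions of linear groups]{Fullness of group measure space von Neumann algebras of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
N. Ozawa showed that all non-singular strongly ergodic essentially free actions of $\mathrm{SL}(3,{\mathbb Z})$ give rise to full factors, and left open the case of $\mathrm{SL}(n,{\mathbb Z})$, $n\geq4$. We give a necessary and sufficient condition for $\Gamma\ltimes L^\infty(X)$ to be a full factor, valid for every non-singular action of every countable linear group. Ozawa's conclusion turns out to fail for $n\geq4$, but only for actions induced from subgroups of infinite index. A linear or virtually torsion-free group satisfies that conclusion if and only if its inner amenable subgroups are all amenable, and we show by an example that this equivalence does not extend to all countable groups. For a discrete or dense subgroup of a simple Lie group acting faithfully on a non-trivial homogeneous space, fullness is equivalent to strong ergodicity.
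\end{abstract}
\maketitle

\section{Introduction}
A von Neumann algebra with separable predual is a \emph{full factor} (\cite{connes}) when all of its centralizing sequences are trivial; see \cite{ah} for the equivalent definition by ultrapowers. If the crossed product $\Ga\ltimes L^\infty(X)$ by a non-singular action $\Ga\acts(X,\mu)$ is a full factor, then the action is \emph{strongly ergodic}: every almost invariant sequence $(E_n)_n$ of measurable sets satisfies $\mu(E_n)\mu(X\setminus E_n)\to0$. The converse is false in general (\cite{cj}), but M. Choda (\cite{choda}) proved it for free probability measure preserving actions of groups that are not inner amenable. Let us say that a countable group $\Ga$ has \emph{property} \HI{} if the converse holds for all of its non-singular essentially free actions. C. Houdayer and Y. Isono (\cite{hi}, see also \cite{michimoto}) established \HI{} for biexact groups. N. Ozawa (\cite[Corollary 4]{ozawa}) did so for groups having a finite index subgroup in which only finitely many elements have non-amenable centralizer. This covers $\SL(3,\IZ)$, and the case of $\SL(n,\IZ)$ with $n\geq4$ was left open in \cite[Example 7]{ozawa}.

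In this paper, we decide fullness for every non-singular action, free or not, of a countable linear group over any field. We show (Theorem~\ref{thm:main}) that a strongly ergodic action fails to give a full factor exactly when it is induced from an action $\La\acts Y$ for which some normal subgroup $A$ of $\La$, with $\La/C_\La(A)$ amenable, contains a sequence of non-trivial elements converging to the identity on $Y$. It follows that $\SL(n,\IZ)$ has \HI{} only for $n\le3$, and that for $n\geq4$ every counterexample is induced from a subgroup of infinite index. More generally, a linear or virtually torsion-free group has \HI{} if and only if its inner amenable subgroups are all amenable (Theorem~\ref{thm:groups}). In view of Choda's theorem one would expect this equivalence for all countable groups, but we disprove it (Theorem~\ref{thm:counter}). We do not have a characterization of \HI{} among all countable groups. Lastly, we extend the fullness assertion of \cite[Theorem 11]{ozawa} from lattices to strongly ergodic actions of arbitrary discrete or dense subgroups of simple Lie groups (Theorem~\ref{thm:lie}).

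The proof starts from Ozawa's construction of an equivariant conditional expectation out of a central sequence. We combine it with ideas of R. Tucker-Drob (\cite{td}), who showed that the conjugation invariant means on a linear group concentrate on its \emph{AC-center}, the subgroup generated by the normal subgroups with co-amenable centralizer. Our criterion has two further precedents. One is the description by V. F. R. Jones and A. Marrakchi (\cite{jones,marrakchi}) of the full crossed products of factors by amenable groups, in terms of discreteness in the outer automorphism group. The other is S. Vaes's criterion for $\Ga\ltimes L^\infty(X)$ to be a factor (see \cite[Section 6.2]{bcdk}).

\section{A criterion for fullness}
Unless otherwise stated, acting groups are countable, and actions are non-singular actions on standard probability spaces, possibly with atoms. We write $(s\cdot f)(x)=f(s^{-1}x)$, and $U_s$ for the Koopman unitary on $L^2(X)$. A non-principal ultrafilter $\omega$ on $\IN$ is fixed. As in \cite{td}, a group is \emph{inner amenable} if it has a conjugation invariant mean which is \emph{diffuse}, i.e., vanishes on finite sets.

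\begin{defn}
A group $\Ga$ satisfies the \emph{minimal condition on centralizers} if there is no infinite strictly decreasing sequence of subgroups of the form $C_\Ga(S)$, $S\subset\Ga$. We call a normal subgroup $A$ of a group $\La$ \emph{amenably central} if $\La/C_\La(A)$ is amenable.

An action $\Ga\acts X$ is \emph{induced from} $\La\acts Y$ if $\La\le\Ga$, the set $Y\subset X$ is $\La$-invariant, and $X=\bigsqcup_{g\in\Ga/\La}gY$ up to null sets. The case $\La=\Ga$ is allowed. A sequence $(a_n)_n$ in $\La$ \emph{converges to the identity on $Y$} if $U_{a_n}\xi\to\xi$ for all $\xi\in L^2(Y)$.

Let $C$ be a normal subgroup of $\Si$. Following \cite{ozawa}, an action $\Si\acts Y$ is \emph{amenable relative to $C$} if there is a $\Si$-equivariant, not necessarily normal, conditional expectation from $L^\infty(\Si/C\times Y)$ onto $L^\infty(Y)$. For $C=\{e\}$ this is amenability in the sense of Zimmer.
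\end{defn}

\begin{rem}\label{rem:facts}
We will use the following facts.
\begin{enumerate}[(a)]
\item Linear groups satisfy the minimal condition, as centralizers are Zariski closed. Under that condition every centralizer is the centralizer of a finite set, so there are only countably many of them.
\item An amenably central subgroup $A$ of $\La$ is amenable, because $A/\cZ(A)$ embeds in $\La/C_\La(A)$.
\item If $\Ga\acts X$ is induced from $\La\acts Y$, then one of these actions is strongly ergodic (resp.\ essentially free) if and only if the other is, and $\Ga\ltimes L^\infty(X)\cong(\La\ltimes L^\infty(Y))\mathbin{\bar\otimes}\IB(\ell_2(\Ga/\La))$.
\item An action which is both amenable and strongly ergodic is atomic (\cite{cfw}, see \cite[Remark 2]{ozawa}).
\item Let an amenable group act on an infinite-dimensional tracial von Neumann algebra $(P,\tau)$, preserving $\tau$. Then there are $\delta>0$ and contractions $y_k\in P$ such that $\tau(y_k)=0$, $\|y_k\|_2\geq\delta$, and $\|s\cdot y_k-y_k\|_2\to0$ for every $s$. This is \cite[Theorem 3.3]{marrakchi}, which builds on \cite{psv}.
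\end{enumerate}
\end{rem}

Let $M=\Ga\ltimes L^\infty(X)$. Its standard form is $L^2(M)=\bigoplus_{t\in\Ga}\lambda(t)L^2(X)$, and $\lambda(t)\xi\lambda(t)^*=U_t\xi$ for $\xi\in L^2(X)$. For $w=\sum_t\lambda(t)w^t\in M$ we put $\|w\|_2^2=\sum_t\int|w^t|^2\,d\mu$, and we have
\begin{equation}\label{eq:comm}
\|w\xi-\xi w\|^2=\sum_{t\in\Ga}\int_X|w^t|^2\,|\xi-U_t^{-1}\xi|^2\,d\mu
\qquad(\xi\in L^2(X)).
\end{equation}
A bounded sequence $(w_n)_n$ in $M$ is centralizing if and only if $\|w_n\eta-\eta w_n\|\to0$ for all $\eta\in L^2(M)$. Since the vectors $\lambda(s)\xi$ are total, this amounts to
\begin{equation}\label{eq:central}
\|w_n\xi-\xi w_n\|\to0\quad\mbox{and}\quad\|w_n-\lambda(s)w_n\lambda(s)^*\|_2\to0
\qquad(\xi\in L^2(X),\ s\in\Ga).
\end{equation}
It is trivial if $\|w_n-c_n\|_2\to0$ for some scalars $c_n$.

\begin{lem}\label{lem:trans}
Let $\Si\acts Y$ be an action, $C$ be a normal subgroup of $\Si$, and $K$ be a countable $\Si$-set on which $C$ acts trivially. Assume that there is a $\Si$-equivariant conditional expectation $\Psi$ from $L^\infty(K\times Y)$ onto $L^\infty(Y)$. If the action on $Y$ of each stabilizer $\Si_p$, $p\in K$, is amenable relative to $C$, then so is $\Si\acts Y$.
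\end{lem}
\begin{proof}
For one point $p$ in each orbit, fix a $\Si_p$-equivariant conditional expectation $\Psi_p$ from $L^\infty(\Si_p/C\times Y)$ onto $L^\infty(Y)$. For $f\in L^\infty(\Si/C\times Y)$, define $\tilde f\in L^\infty(K\times Y)$ by
\[
\tilde f(gp,\,\cdot\,)=g\cdot\Psi_p\bigl((g^{-1}\cdot f)|_{\Si_p/C\times Y}\bigr)\qquad(g\in\Si).
\]
The right hand side depends only on $g\Si_p$. The map $f\mapsto\tilde f$ is positive, $\Si$-equivariant, and the identity on $L^\infty(Y)$. So $f\mapsto\Psi(\tilde f)$ is the required expectation.
\end{proof}

\begin{lem}\label{lem:const}
Let $C\acts(Y,\nu)$ be strongly ergodic and $D$ be a countable set. Let $h_n\colon Y\to\ell_1(D)_+$ be uniformly bounded measurable maps such that $\int\|h_n(s^{-1}y)-h_n(y)\|_1\,d\nu(y)\to0$ for every $s\in C$. Then $\zeta_n:=\int h_n\,d\nu$ satisfies $\int\|h_n(y)-\zeta_n\|_1\,d\nu(y)\to0$.
\end{lem}
\begin{proof}
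We may pass to subsequences. Take a Poisson point process on $D\times[0,\infty)$ whose intensity is counting measure times Lebesgue measure. Let $E_n$ be the random set of those $y$ for which the process has an odd number of points $(t,r)$ with $r<h_n(y)(t)$. The probability that $E_n$ contains exactly one of two given points $y,y'$ is $\rho(\|h_n(y)-h_n(y')\|_1)$, where $\rho(u)=(1-e^{-2u})/2\le u$. Hence $\IE\,\nu(E_n\bigtriangleup sE_n)\to0$ for all $s\in C$, and along a subsequence $(E_n)_n$ is almost surely almost invariant. Strong ergodicity and dominated convergence give
\[
\iint\rho(\|h_n(y)-h_n(y')\|_1)\,d\nu(y)\,d\nu(y')=2\,\IE\bigl[\nu(E_n)(1-\nu(E_n))\bigr]\to0.
\]
As the maps $h_n$ are uniformly bounded, the same holds without $\rho$.
\end{proof}

In particular, for a strongly ergodic action, bounded almost invariant sequences of functions are asymptotically constant. The first part of the next lemma is well known (cf.\ \cite{js}). For measure preserving actions the second part is contained in \cite{hayes}, and its analogue for factors is in \cite{bmo}.

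\begin{lem}\label{lem:coamen}
Let $C\acts(Y,\nu)$ be ergodic but not strongly ergodic.
\begin{enumerate}[\rm(1)]
\item There is an almost invariant sequence $(E_n)_n$ with $\nu(E_n)\to1/2$.
\item If the action extends to a group $\La$ in which $C$ is normal with amenable quotient, then $\La\acts Y$ is not strongly ergodic.
\end{enumerate}
\end{lem}
\begin{proof}
Let $P$ be the algebra of $C$-fixed elements in the ultrapower $L^\infty(Y)^\omega$, with the trace $\tau$ given by $\nu$. Take an almost invariant sequence $(F_m)_m$ with $\nu(F_m)\to c\in(0,1)$. By ergodicity $1_{F_m}\to c$ ultraweakly. Given a projection $p=(1_{E_n})_n\in P$, choose $m(n)\geq n$ with $|\nu(E_n\cap F_{m(n)})-c\nu(E_n)|<1/n$. Then $(1_{E_n\cap F_{m(n)}})_n\in P$ is a subprojection of $p$ of trace $c\tau(p)$. Thus $P$ is diffuse, and (1) follows.

In the situation of (2), the group $\La/C$ acts on $P$. For $f=(f_n)_n\in P$, the ultraweak limit $\lim_\omega f_n$ is $C$-invariant and hence is the constant $\tau(f)$. Therefore $\tau$ is $\La$-invariant on $P$, although $\nu$ need not be. Remark~\ref{rem:facts}(e) and a diagonal argument yield a bounded almost $\La$-invariant sequence in $L^\infty(Y)$ which is not asymptotically constant.
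\end{proof}

We let $\Ga$ act on $\Ga\times X$ by $s(t,x)=(sts^{-1},sx)$, and write $1_S$ for $1_{S\times X}$ when $S\subset\Ga$. The following construction is taken from the proof of \cite[Theorem 3]{ozawa}.

\begin{lem}\label{lem:mean}
Assume that $\Ga\acts X$ is strongly ergodic and $M$ is not a full factor. Then there is a centralizing sequence $(w_n)_n$ such that the functions $h_n^t:=|w_n^t|^2$ satisfy $h_n^e\to0$ and $\sum_th_n^t\to1$ in $L^1(X)$, and
\begin{equation}\label{eq:equiv}
\sum_{t\in\Ga}\|h_n^t-s\cdot h_n^{s^{-1}ts}\|_{L^1(X)}\to0\qquad(s\in\Ga).
\end{equation}
The ultraweak limit $\Phi(f)=\lim_\omega\sum_th_n^tf(t,\,\cdot\,)$ defines a $\Ga$-equivariant conditional expectation from $L^\infty(\Ga\times X)$ onto $L^\infty(X)$. If the action is essentially free, then $\Phi(1_{\{t\}})=0$ for all $t\in\Ga$.
\end{lem}
\begin{proof}
Take a non-trivial centralizing sequence $(w_n)_n$. The sequence $(w_n^e)_n$ is almost invariant, hence asymptotically constant. After subtracting scalars, passing to a subsequence and rescaling, we have $\|w_n^e\|_2\to0$ and $\|w_n\|_2\to1$. The $t$-th coefficient of $\lambda(s)w_n\lambda(s)^*$ is $s\cdot w_n^{s^{-1}ts}$. So, by the Cauchy--Schwarz inequality, the sum in \eqref{eq:equiv} is at most $2\|w_n\|\,\|w_n-\lambda(s)w_n\lambda(s)^*\|_2$. This proves \eqref{eq:equiv}. The functions $\sum_th_n^t\le\|w_n\|^2$ are then almost invariant, so they converge to $1$. It follows that $\Phi$ is a conditional expectation, and it is equivariant by \eqref{eq:equiv}.

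If $E\cap t^{-1}E=\emptyset$, then \eqref{eq:comm} with $\xi=1_E$ gives $\int_Eh_n^t\,d\mu\to0$. When the action is essentially free and $t\neq e$, countably many such sets $E$ cover $X$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Ga$ be a countable group satisfying the minimal condition on centralizers, for instance a linear group, and let $\Ga\acts(X,\mu)$ be any non-singular action. Then $\Ga\ltimes L^\infty(X)$ is a full factor if and only if the action is strongly ergodic and satisfies the following condition.
\begin{itemize}
\item[\rm(D)] Whenever the action is induced from $\La\acts Y$ and $A$ is an amenably central subgroup of $\La$, no sequence in $A\setminus\{e\}$ converges to the identity on $Y$.
\end{itemize}
The ``only if'' part holds for every countable group.
\end{thm}

\begin{proof}
We begin with the ``only if'' part, following the pattern of the proof of \cite[Theorem A]{marrakchi}. A non-trivial almost invariant sequence of sets is a non-trivial centralizing sequence, by \eqref{eq:central}. Suppose next that (D) fails for $\La$, $Y$, $A$ and $(a_n)_n$. By Remark~\ref{rem:facts}(c) we may assume that $\La=\Ga$ and $Y=X$. Let $B$ be the subgroup of the algebraic ultrapower of $A$ generated by the classes of the sequences $(sa_ns^{-1})_n$, $s\in\Ga$. It is countable and non-trivial, and each of its elements is represented by a sequence converging to the identity on $X$. The group $\Ga$ acts on $B$ by conjugation, through the amenable group $\Ga/C_\Ga(A)$. The group von Neumann algebra $L(B)$ embeds equivariantly and trace-preservingly in the tracial ultrapower $L(A)^\omega$. Take $\delta>0$ and $y_k\in L(B)$ as in Remark~\ref{rem:facts}(e). If $B$ is finite, we let every $y_k$ be the average of the non-trivial elements of $B$.

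Elements $y$ of $L(A)\subset M$ have scalar coefficients, so \eqref{eq:comm} gives $\|y\xi-\xi y\|\le2\|y\|_2\|\xi\|$ for $\xi\in L^2(X)$. Hence $(z_n)_n\mapsto\lim_\omega\|z_n\xi-\xi z_n\|$ is a $\|\cdot\|_2$-continuous seminorm on $L(A)^\omega$. It vanishes on $B$, and thus on $L(B)$. Represent $y_k$ by contractions $y_{k,n}\in L(A)$. Since $\Ga$ is countable and $L^2(X)$ is separable, we can choose $n(k)$ so that $w_k:=y_{k,n(k)}$ satisfies \eqref{eq:central}, $w_k^e\to0$, and $\|w_k\|_2\geq\delta/2$. This is a non-trivial centralizing sequence.

For the ``if'' part, assume that the action is strongly ergodic and $M$ is not a full factor. Let $w_n$, $h_n^t$ and $\Phi$ be as in Lemma~\ref{lem:mean}. We show in four steps that (D) fails.

\smallskip\noindent\emph{Step 1: the support of $\Phi$.}
Let $\cL=\{C_\Ga(S):S\subset\Ga\}$. This family is countable and closed under intersection and conjugation. For a.e.\ $x$, the family $\{D\in\cL:\Phi(1_D)(x)=1\}$ contains $\Ga$ and is closed under finite intersections, because $1_{D\cap D'}\geq1_D+1_{D'}-1$. By the minimal condition it has a least element $D_x$. The map $x\mapsto D_x$ is measurable and satisfies $D_{sx}=sD_xs^{-1}$. Choose $D\in\cL$ such that $Y_0:=\{x:D_x=D\}$ is non-null, and let $\La_0$ be the normalizer of $D$. By ergodicity, $\Ga\acts X$ is induced from $\La_0\acts Y_0$. The subgroup $C:=C_\Ga(D)$ is normal in $\La_0$.

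\smallskip\noindent\emph{Step 2: $\La_0\acts Y_0$ is amenable relative to $C$.}
We prove that $L\cap\La_0\acts Y_0$ is amenable relative to $C$ for every $L\in\cL$ containing $C$; the case $L=\Ga$ is our assertion. By the minimal condition, we may assume this for all members of $\cL$ which contain $C$ and are strictly smaller than $L$. Put $\Si=L\cap\La_0$. There is nothing to prove if $\Si=C$. Otherwise $D':=D\cap C_\Ga(\Si)\in\cL$ is a proper subgroup of $D$. The set $K:=D\setminus D'$ is invariant under conjugation by $\Si$, and $C$ fixes it pointwise. By the definition of $D_x$, the $\Si$-invariant function $\Phi(1_K)$ equals $1-\Phi(1_{D'})$ and is strictly positive a.e.\ on $Y_0$. Extending functions by zero, we obtain a $\Si$-equivariant conditional expectation
\[
L^\infty(K\times Y_0)\ni f\mapsto\Phi(f)/\Phi(1_K)\in L^\infty(Y_0).
\]
The stabilizer of $t\in K$ in $\Si$ is $(L\cap C_\Ga(t))\cap\La_0$. Here $L\cap C_\Ga(t)\in\cL$ contains $C$, and it is strictly smaller than $L$ since $t$ does not centralize $\Si$. Lemma~\ref{lem:trans} completes the induction.

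\smallskip\noindent\emph{Step 3: passing to an ergodic component of $C$.}
Write $L^\infty(Y_0)^C=L^\infty(Z)$. The expectation of Step 2 maps $C$-invariant functions to $C$-invariant functions, so it restricts to an equivariant conditional expectation $\Psi$ from $L^\infty(\La_0/C\times Z)$ onto $L^\infty(Z)$. Thus $\La_0/C\acts Z$ is amenable. It is also strongly ergodic, being a quotient of $\La_0\acts Y_0$, and so it is atomic by Remark~\ref{rem:facts}(d). Let $Y\subset Y_0$ correspond to an atom of $Z$ and let $\La\le\La_0$ be its stabilizer. Then $\Ga\acts X$ is induced from $\La\acts Y$, and $C\acts Y$ is ergodic. Evaluating $\Psi$ at the atom gives a $\La$-invariant mean on $\La_0/C$, so $\La/C$ is amenable. Since $\La\acts Y$ is strongly ergodic, so is $C\acts Y$ by Lemma~\ref{lem:coamen}(2). Moreover, $A:=D\cap\La$ is normal in $\La$ and is centralized by $C$. Hence it is amenably central.

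\smallskip\noindent\emph{Step 4: finding the sequence.}
Since $\Phi(1_D)=1$ on $Y$, after passing to a subsequence we have $\sum_{t\notin D}h_n^t\to0$ in $L^1(Y)$. As $C$ centralizes $D$, \eqref{eq:equiv} shows that Lemma~\ref{lem:const} applies to $C\acts Y$ and $h_n(y)=(h_n^t(y))_{t\in D}$. We obtain $\zeta_n\in\ell_1(D)_+$ such that
\[
\sum_{t\in D}\|h_n^t-\zeta_n(t)\|_{L^1(Y)}\to0,
\quad\mbox{and hence}\quad
\sum_{t\in D\setminus\{e\}}\zeta_n(t)\to1.
\]
Take a dense sequence $(\xi_j)_j$ in $L^2(Y)$ and put
\[
\theta(t)=\sum_{j\geq1}2^{-j}\int_Y\min\{1,|\xi_j-U_t^{-1}\xi_j|^2\}\,d\mu.
\]
By \eqref{eq:comm} and \eqref{eq:central}, $\sum_{t\in D}\zeta_n(t)\theta(t)\to0$. So there are $a_n\in D\setminus\{e\}$ with $\theta(a_n)\to0$. For each $j$, the sequence $1_YU_{a_n}^{-1}\xi_j$ is bounded in $L^2(Y)$ and converges to $\xi_j$ in measure, hence weakly. Therefore $\ip{U_{a_n}^{-1}\xi_j,\xi_j}\to\|\xi_j\|^2$, and $U_{a_n}\xi\to\xi$ for all $\xi\in L^2(Y)$. In particular, for large $n$ the set $a_nY\cap Y$ is non-null, which forces $a_n\in\La$ and so $a_n\in A\setminus\{e\}$. Thus (D) fails.
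\end{proof}

Some hypothesis on $\Ga$ is needed in the ``if'' part: the action of $\bigoplus_{\IN}F_2$ on a point satisfies (D), but the group factor is not full. The next corollary is a non-singular form of Choda's theorem, since a probability measure preserving action is never induced from a subgroup of infinite index.

\begin{cor}\label{cor:choda}
Let $\Ga$ be a countable group which satisfies the minimal condition on centralizers and is not inner amenable. If a strongly ergodic essentially free action $\Ga\acts X$ is not induced from a subgroup of infinite index, then $\Ga\ltimes L^\infty(X)$ is a full factor.
\end{cor}
\begin{proof}
Suppose that (D) fails for $\La$, $Y$, $A$ and $(a_n)_n$. By essential freeness the sequence takes infinitely many values, so $A$ is infinite. The amenable group $\La/C_\La(A)$ preserves a probability measure on $\beta A\setminus A$, that is, a diffuse mean on $A$. Averaging its conjugates over the finite set $\Ga/\La$ shows that $\Ga$ is inner amenable, a contradiction.
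\end{proof}

\section{Groups with or without Houdayer and Isono's property}
We first give a sufficient condition and a necessary condition for \HI, both valid for all countable groups. The sufficient condition is implied by the hypothesis of \cite[Corollary 4]{ozawa}, as one sees by taking two suitable elements in one coset of the finite index subgroup.

\begin{prop}\label{prop:suff}
Assume that every infinite subset of a countable group $\Ga$ has a finite subset with amenable centralizer. Then $\Ga$ has \HI, and every inner amenable subgroup of $\Ga$ is amenable.
\end{prop}
\begin{proof}
We claim that an action $\Ga\acts X$ is amenable if there is an equivariant conditional expectation $\Phi$ from $L^\infty(\Ga\times X)$ onto $L^\infty(X)$ with $\Phi(1_{\{t\}})=0$ for all $t$. Suppose that it is not. We choose distinct elements $t_1,t_2,\ldots$ such that the action of $\Si_k:=C_\Ga(\{t_1,\ldots,t_k\})$ on $X$ is non-amenable for all $k\geq0$. Given $t_1,\ldots,t_k$, the set $K=\Ga\setminus\{t_1,\ldots,t_k\}$ is $\Si_k$-invariant and $\Phi(1_K)=1$. So Lemma~\ref{lem:trans}, with $C=\{e\}$, provides $t_{k+1}\in K$. All the groups $\Si_k$ are then non-amenable, contrary to the assumption. This proves the claim.

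Suppose that a strongly ergodic essentially free action gave a non-full factor $M$. By Lemma~\ref{lem:mean} and the claim, the action is amenable, hence atomic. But then $M\cong\IB(\ell_2(\Ga))$, which is full. For the last assertion, note that the assumption passes to subgroups, and apply the claim to the action of an inner amenable subgroup on a point.
\end{proof}

Central sequences coming from commuting subgroups are a familiar device for measure preserving actions (see \cite{js,td}). For non-singular actions it suffices to produce them for a subgroup.

\begin{prop}\label{prop:nec}
Let $\Ga$ be a countable group. Assume that an amenable subgroup $A\le\Ga$ has non-amenable centralizer and admits a faithful unitary representation whose image is not discrete in the strong operator topology. Then $\Ga$ does not have \HI. If $\Ga$ satisfies the minimal condition on centralizers, then conversely the failure of \HI{} implies that such a subgroup exists.
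\end{prop}
\begin{proof}
Let $\pi$ be the representation, which we may take on a separable space, and let $a_n\in A\setminus\{e\}$ satisfy $\pi(a_n)\to1$. The group $\La=A\,C_\Ga(A)$ is non-amenable and $A$ is amenably central in it. Let $\rho$ be the representation of $\La$ induced from $\pi$, and let $\La\acts Y$ be the Gaussian action of the underlying orthogonal representation (see \cite{kechris}). It is essentially free because $\rho$ is faithful. Since $A$ is amenable, $\rho$ is weakly contained in the regular representation. Hence so is the Koopman representation on $L^2(Y)\ominus\IC$, which is contained in $\bigoplus_{k\geq1}(\rho\oplus\bar\rho)^{\otimes k}$. Thus $\La\acts Y$ is strongly ergodic. Representatives of $\La/A$ can be chosen in $C_\Ga(A)$, so $\rho|_A$ is a multiple of $\pi$. Therefore $(a_n)_n$ converges to the identity on $Y$. The induced action of $\Ga$ is strongly ergodic and essentially free, and it violates (D). By Theorem~\ref{thm:main} its factor is not full.

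Conversely, suppose that a strongly ergodic essentially free action violates (D) for $\La$, $Y$, $A$ and $(a_n)_n$. The Koopman representation of $A$ on $L^2(Y)$ is faithful and has non-discrete image. In particular $Y$ is not atomic, since otherwise $L^2(Y)\cong\ell_2(\La)$. By Remark~\ref{rem:facts}(d), $\La$ is non-amenable, and hence so is $C_\La(A)$. Finally, $A$ is amenable by Remark~\ref{rem:facts}(b).
\end{proof}

\begin{thm}\label{thm:groups}
Let $\Ga$ be a countable group which is linear over some field or has no infinite torsion subgroup. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item $\Ga$ has \HI.
\item Every infinite abelian subgroup of $\Ga$ has amenable centralizer.
\item Every inner amenable subgroup of $\Ga$ is amenable.
\end{enumerate}
The implications {\rm(i)}$\Rightarrow${\rm(ii)} and {\rm(iii)}$\Rightarrow${\rm(ii)} hold for all countable groups.
\end{thm}
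\begin{proof}
An infinite abelian group embeds in the compact group $\IT^{\IN}$, necessarily with non-discrete image. So (i) implies (ii) by Proposition~\ref{prop:nec}. A group with infinite center is inner amenable, so (iii) implies (ii).

Now assume (ii). It suffices to verify the hypothesis of Proposition~\ref{prop:suff}. Suppose that all finite subsets of an infinite set $S\subset\Ga$ have non-amenable centralizer. Then so do all elements of the group $\ip{S}$, which is therefore an infinite torsion group by (ii). So we are in the linear case, and $C_\Ga(S)$ is non-amenable by the minimal condition. A linear torsion group is locally finite (\cite[Chapter 4]{wehrfritz}), and an infinite locally finite group has an infinite abelian subgroup (\cite{hk}). Such a subgroup of $\ip{S}$ contradicts (ii).
\end{proof}

\begin{exa}
If $\Ga$ has a torsion-free subgroup $\La$ of finite index, then (ii) says that all non-trivial elements of $\La$ have amenable centralizer. So for virtually torsion-free groups, Ozawa's sufficient condition is also necessary. By Selberg's lemma and the Tits alternative, a finitely generated subgroup of $\GL(n,\IC)$ has \HI{} if and only if it does not contain $F_2\times\IZ$.
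\end{exa}

\begin{exa}
The group $\SL(n,\IZ)$ has \HI{} for $n\le3$ by \cite{ozawa}. For $n\geq4$ it does not, because it contains $\SL(2,\IZ)\times\SL(2,\IZ)$ and hence $\La=F_2\times\IZ$. For an explicit counterexample, let $\La$ act on $\IT^{F_2}$, with $F_2$ acting by the shift and $\IZ$ by the same irrational rotation in every coordinate, and induce to $\SL(n,\IZ)$. On the other hand, $\SL(n,\IZ)$ is not inner amenable for $n\geq2$. So by Corollary~\ref{cor:choda}, each of its strongly ergodic essentially free actions which is not induced from a subgroup of infinite index gives a full factor.
\end{exa}

We now show that the hypothesis of Theorem~\ref{thm:groups} cannot be dropped. The group is a permutational wreath product over a free group, as is an example in the introduction of \cite{td}.

\begin{thm}\label{thm:counter}
There is a countable group which does not have \HI, although all of its inner amenable subgroups are amenable.
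\end{thm}
\begin{proof}
Let $Q\le\SL(2,\IZ)$ be the free subgroup of finite index with basis $S=\{\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right),\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)\}$, and let $N_n\le Q$ be the kernel of reduction modulo $3^n$. The action of $Q$ on $P=\varprojlim Q/N_n$ is free, and it has spectral gap by Selberg's theorem (see \cite[Chapter 4]{lubotzky}). Let $K=\prod_{k\geq1}\IZ/2\IZ$, and let $A=\bigoplus_{k\geq1}\IZ/2\IZ\subset K$ have standard basis $(e_k)_k$. Equip $W=P\times K^Q$ with the Haar measure $m$. We let $Q$ act on $W$ by translation and shift. We let $A$ act trivially on $P$, and by the same translation in every coordinate of $K^Q$. This defines a free measure preserving action of $Q\times A$ whose restriction to $Q$ has spectral gap.

We regard $(w,s)\in W\times S$ as an edge from $w$ to $sw$, and measure sets of edges by $m$ times counting measure. By spectral gap, there is $\ve>0$ such that the edge boundary of any $E\subset W$ with $1/10\le m(E)\le9/10$ has measure greater than $2\ve$.

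\smallskip\noindent\emph{The group.}
Enumerate the non-trivial cyclically reduced words as $h_1,h_2,\ldots$. Choose $n_1<n_2<\cdots$ such that the orders $o_k$ of $h_k$ in $V_k:=Q/N_{n_k}$ satisfy $\sum_k1/o_k<\ve$. We define subgraphs $\cG_k$ of the Schreier graphs of $V_k$ inductively. In each $\ip{h_k}$-orbit in $V_k$, choose a point $v$ and delete one edge of the path from $v$ to $h_kv$ spelled by $h_k$. Delete also all edges lying over those deleted at earlier stages. Complete $\cG_k$ to the Schreier graph of a $Q$-set $I_k\supset V_k$, by attaching an infinite tree in place of each missing half-edge. These sets have the following properties.
\begin{enumerate}[(a)]
\item For $l\geq k$ there is a $Q$-equivariant map $I_l\to I_k$.
\item The element $h_k$ has no finite orbit in $I_k$.
\item No non-amenable subgroup of $Q$ preserves a diffuse mean on $I_k$.
\end{enumerate}
For (a), extend the projection $\cG_l\to\cG_k$ equivariantly along the trees. For (b), a closed path spelled by a power of $h_k$ has no backtracking, even cyclically, so it avoids the trees and lies in $\cG_k$. But such a path would use a deleted edge. For (c), let $\beta(i)\in Q$ be the word spelled by the shortest path from $V_k$ to $i\in I_k$. Then $\beta(si)=s\beta(i)$ for $s\in S$, unless the edge $(i,s)$ lies in the finite graph $\cG_k$. So $\beta$ pushes a diffuse $H$-invariant mean forward to a left $H$-invariant mean on $Q$, and $H$ is amenable.

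Put $I=\bigsqcup_kI_k$, $B=\bigoplus_I\IZ/2\IZ$, and $\Ga=B\rtimes Q$. We identify $B$ with the set of finite subsets of $I$.

\smallskip\noindent\emph{Inner amenable subgroups of $\Ga$ are amenable.}
Let $H\le Q$ be non-amenable. By (c), $H$ has only finitely many finite orbits in each $I_l$, and they carry every $H$-invariant mean on $I_l$. The group $H$ contains a conjugate of some $h_k$. By (a) and (b), there is no $H$-invariant mean on $\bigsqcup_{l\geq k}I_l$. Hence the union $F$ of the finite $H$-orbits in $I$ is finite, and $I\setminus F$ has no $H$-invariant mean.

Now suppose that a non-amenable subgroup of $\Ga$ has a diffuse conjugation invariant mean. Its image $H$ in $Q$ is non-amenable. Non-trivial elements of $H$ have cyclic centralizers, so the image of the mean on $H$ is concentrated at $e$ (Lemma~\ref{lem:trans} with $Y$ a point). Thus we have a diffuse $H$-invariant mean on $B$. It gives full mass to the sets $b\not\subset F$. Averaging the uniform probability measures on $b\setminus F$ gives an $H$-invariant mean on $I\setminus F$, a contradiction.

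\smallskip\noindent\emph{The group $\Ga$ does not have \HI.}
Let $\pi_k\colon W\to V_k$ be the projection. Let $\cG$ be the graph on $W$ consisting of the edges whose projections lie in $\cG_k$ for all $k$, and let $\cS$ be the equivalence relation it generates. The missing edges have measure at most $\sum_k1/o_k<\ve$. So every $\cS$-invariant set has measure less than $1/10$ or greater than $9/10$. The invariant sets of the first kind are then closed under countable unions, and hence $\cS$ has an ergodic component $W_0$ with $m(W_0)>9/10$. The relation $\cS|_{W_0}$ is strongly ergodic. Otherwise Lemma~\ref{lem:coamen}(1), applied to a countable group generating it, would give sets of measure close to $m(W_0)/2$ whose edge boundaries in $W\times S$ have measure less than $2\ve$.

The group $A$ preserves $\cG$ and $m$, and hence $W_0$. So
\[
\cR=\{(qaw,w):w\in W_0,\ a\in A,\ q\in Q,\ (qw,w)\in\cS\}
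\]
is a strongly ergodic equivalence relation on $W_0$. The unitaries in $L(\cR)$ given by the elements $e_k$ have trace zero. They commute with $A$ and with the partial isometries given by the edges of $\cG$. They asymptotically commute with $L^\infty(W_0)$, since $e_k\to0$ in $K$. Therefore the $\mathrm{II}_1$ factor $L(\cR)$ is not full.

For $w\in W_0$, define an embedding $\iota_w\colon A\to B$ by $\iota_w(e_k)=\{\pi_k(w)\}\subset I_k$. We have $\iota_{aw}=\iota_w$ for $a\in A$. If $(qw,w)\in\cS$, then a path in $\cG$ from $w$ to $qw$ projects to a path in $\cG_k$. So $\pi_k(qw)=q\pi_k(w)$ in $I_k$, and $\iota_{qw}(a)=q\iota_w(a)q^{-1}$. It follows that $c(qaw,w):=q\iota_w(a)$ is a cocycle $c\colon\cR\to\Ga$, which takes the value $e$ only on the diagonal. Let $X$ be the quotient of $\Ga\times W_0$ by the measure preserving relation
\[
(g,w)\sim(g\,c(w',w)^{-1},w')\qquad((w',w)\in\cR).
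\]
Each class meets each $\{g\}\times W_0$ at most once, so $X$ is a standard $\sigma$-finite measure space. The group $\Ga$ acts freely on $X$ by left multiplication. The subset $\{e\}\times W_0$ meets every orbit, and the orbit relation restricts to $\cR$ on it. Hence $\Ga\acts X$ is strongly ergodic, and $\Ga\ltimes L^\infty(X)$ is an amplification of $L(\cR)$, which is not full.
\end{proof}

\begin{rem}
We do not know whether (i) implies (iii) for all countable groups, that is, whether every non-amenable inner amenable group fails \HI.
\end{rem}

\section{Actions of discrete or dense subgroups on homogeneous spaces}
Let $G$ be a connected simple Lie group with finite center $\cZ(G)$, and let $H\neq G$ be a closed subgroup. We equip $G/H$ with a $G$-quasi-invariant probability measure. For a lattice $\Ga$ and non-amenable $H$, the action $\Ga\acts G/H$ is strongly ergodic and its crossed product is full if it is a factor (\cite[Theorem 11]{ozawa}). We show that the second assertion is a consequence of the first, and that finite covolume plays no role in this implication.

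\begin{thm}\label{thm:lie}
Let $\Ga\le G$ be a countable subgroup which is either discrete or dense, and assume that $\Ga\cap\cZ(G)\cap H=\{e\}$. Then $\Ga\ltimes L^\infty(G/H)$ is a full factor if and only if $\Ga\acts G/H$ is strongly ergodic.
\end{thm}
\begin{proof}
For $S\subset G$, the group $C_G(S)$ is an open subgroup of the preimage of the centralizer of $\Ad(S)$ in $\Ad(G)$. The latter centralizer is open in a real algebraic group, so $C_G(S)$ has finitely many connected components. Hence $G$, and with it $\Ga$, satisfies the minimal condition on centralizers. By Theorem~\ref{thm:main} it suffices to verify (D). Suppose that it fails for $\La$, $Y$, $A$ and $(a_n)_n$.

The space $L^2(Y)$ is infinite-dimensional, so it contains a non-zero vector $\xi$ orthogonal to the $G$-invariant vectors of $L^2(G/H)$. Since $U_{a_n}\xi\to\xi$, the Howe--Moore theorem (\cite{hm}) on the vanishing of matrix coefficients at infinity shows that $(a_n)_n$ is bounded in $G$. We may assume that $a_n\to z\in G$. Then $U_z$ is the identity on $L^2(Y)$, so $z$ fixes a.e.\ point of $Y$. By analyticity $z$ acts trivially on $G/H$, and so $z\in\cZ(G)\cap H$. The assumption on $\Ga$ gives $a_n\neq z$ for all $n$. Therefore $A$ is infinite and $\Ga$ is not discrete, hence dense.

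For all $g$ in a neighborhood $O$ of $e$ in $G$, the set $gY\cap Y$ is non-null. So $\Ga\cap O\subset\La$, and $\La$ is dense as well. The closure of $C_\La(A)$ is then normal in $G$. It is not all of $G$, because $A$ is infinite and $\cZ(G)$ is finite. Hence $C_\La(A)$ is finite and $\La$ is amenable. By the Tits alternative the dense subgroup $\Ad(\La)$ of $\Ad(G)$ is virtually solvable, which is impossible.
\end{proof}

\begin{exa}
Suppose that $G$ has trivial center and $\Ga\le G$ is a countable dense subgroup such that the matrices of $\Ad(\Ga)$ have algebraic entries in some basis of the Lie algebra. By \cite{bis}, the translation action $\Ga\acts G$ is strongly ergodic, and hence so are its quotients. Therefore $\Ga\ltimes L^\infty(G/H)$ is a full factor for every proper closed subgroup $H$, amenable or not.
\end{exa}

\end{document}
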